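\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\de}{\partial}
\newcommand{\lea}{\lessapprox}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\step}[1]{\medskip\noindent{\em #1}\par\nopagebreak\smallskip}

\begin{document}
\title[Non-uniqueness for NLS on product spaces]{Non-uniqueness for the mass subcritical Nonlinear Schr\"odinger equation on product spaces}
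\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing mass subcritical Nonlinear Schr\"odinger equation on $\R^n\times M^k$, with $M^k$ compact. Terracini, Tzvetkov and Visciglia proved that its ground states are stable provided that the Cauchy problem is globally well posed in the energy space, as they expected it to be. We disprove this expectation. If $M^k$ is a round sphere of dimension $k\geq 6$, then for every $n\geq 1$ and arbitrarily small powers there is a dense set of data in $H^1$ which generate two different finite energy solutions. Moreover no choice of solutions depends continuously on the data. The proof is based on an infinite chain of transverse instabilities.
\end{abstract}
\maketitle

\section{Introduction}

Let $M^k$ be a compact Riemannian manifold of dimension $k$. This paper is about the Cauchy problem
\begin{equation}\label{NLS}
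\left\{\begin{array}{l}
i\de_t u+\Delta_{x,y}u+|u|^\al u=0,\qquad (t,x,y)\in\R\times\R^n\times M^k,\\
u(0)=\varphi\in H^1(\R^n\times M^k),
\end{array}\right.
\end{equation}
for $0<\al<4/(n+k)$. In this range the mass $\|u\|_{L^2}^2$ and the energy
$$
\E(u)=\int\Big(\frac12|\nabla_{x,y}u|^2-\frac1{2+\al}|u|^{2+\al}\Big)
$$
bound the $H^1$ norm, by the Gagliardo--Nirenberg inequality. We call {\em weak solution} a function $u\in C(\R;L^2)\cap L^\infty(\R;H^1)$ which solves \eqref{NLS} in the sense of distributions and satisfies $\E(u(t))\leq\E(\varphi)$ for all $t$. Weak solutions exist for all data. They conserve the mass, and $u(t)\to\varphi$ strongly in $H^1$ as $t\to0$.

Terracini, Tzvetkov and Visciglia \cite{TTV} studied the minimizers of $\E$ at fixed mass. Following \cite{CL}, they showed that the set of minimizers is orbitally stable if \eqref{NLS} is globally well posed in a neighborhood of it. They verified this hypothesis for $k=1$. For general $M^k$ they expected a well defined global dynamics, and left the question open. Our main result gives a negative answer.

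\begin{thm}\label{main}
Let $n\geq1$, $k\geq6$, let $M^k=S^k$ be the round sphere and let
\begin{equation}\label{range}
0<\al<\min\Big\{\frac4{n+k},\frac2n\Big\}.
\end{equation}
There is a dense set $\mathcal D\subset H^1(\R^n\times S^k)$ such that for every $\varphi\in\mathcal D$ the problem \eqref{NLS} has two weak solutions which do not coincide on any interval $[0,T]$, $T>0$.
\end{thm}

If $n\leq k$, then \eqref{range} is the whole mass subcritical range. The next theorem shows that well-posedness cannot be restored by working in a smaller class of solutions.

\begin{thm}\label{noflow}
Let $n\geq1$, $k\geq 6$ and $0<\al\leq2/(n+k-2)$. Every $\varphi\in\mathcal D$ is the limit in $H^1(\R^n\times S^k)$ of two sequences $\varphi_J^+,\varphi_J^-\in C_c^\infty$ such that, for any weak solutions $u_J^\pm$ with these data and any $T>0$,
$$
\liminf_{J\to\infty}\ \sup_{0\leq t\leq T}\|u_J^+(t)-u_J^-(t)\|_{L^2}>0.
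$$
\end{thm}

For these powers, therefore, no nonempty open subset of $H^1$ carries a continuous flow of energy conserving solutions, even for a short time. In particular the hypothesis of \cite[Theorem 1.2]{TTV} fails for every value of the mass.

\begin{remark}
By considering functions which are constant along $M'$, one gets non-uniqueness on $\R^n\times S^k\times M'$ for every compact $M'$. Moreover, given $s<(k-1)/4$, one can take $\mathcal D\subset H^s$.
\end{remark}

\begin{remark}
We do not know whether the solutions in Theorem \ref{main} conserve the energy for $t>0$. The dimensions $k\leq5$ are not covered, nor are the powers $2/n\leq\al<4/(n+k)$, which exist when $n>k$.
\end{remark}

Let us compare these statements with earlier work. On the euclidean space the mass subcritical equation is globally well posed in $L^2$ \cite{Ts}, and weak solutions are unique \cite{K,C}. For positive results on manifolds and on products we refer to \cite{BGT1,TV,TTV,Ta}. The closest negative result is due to Burq, G\'erard and Tzvetkov \cite{BGT0}. Using spherical harmonics concentrated on an equator, they proved that on $S^6$ the flow cannot be uniformly continuous on bounded sets of $H^1$, even for nonlinearities of very slow growth. We use the same harmonics, and the condition $k\geq6$ has the same origin. See \cite{QSZZ} for recent ill-posedness results on $S^2$. Non-uniqueness is known for the periodic equation in classes of very rough solutions \cite{Ch,Pe}, which have infinite energy.

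Here is the idea of the proof. For each large $N$ there is a standing wave concentrated on an equator, with angular momentum $N$ and $H^1$ norm about $N^{(5-k)/4}$. We call it a ring. It is subject to the transverse instability of Zakharov and Rubenchik \cite{ZR,RT}, at a rate which tends to infinity with $N$. Our data contain infinitely many rings, and each of them flies through the preceding, larger one. A ring which has started to deform gives its target a slightly different impulse from a ring which has not. The instability of the target amplifies this difference in time for the next collision. Since the times are summable, a perturbation can arrive from $N=\infty$.

Cascades of errors of this kind were proposed for fluids by Lorenz \cite{Lo}, and related mechanisms produce non-uniqueness in \cite{Vi,ABC,CP}. We also borrow Grenier's high order approximations of unstable solutions \cite{G}, and the idea of localizing conservation laws around moving solitons \cite{MMT}.

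The main difficulty is that we lose control of a ring soon after its collision, while the impulse it has left is only quadratic in its size. We must show that its remains, whatever they do, affect the target less than this impulse. This is done in Section \ref{control}. Sections \ref{eucl} and \ref{rings} describe a single ring, and Section \ref{chain} constructs the chain.

\begin{notation}
From now on $M^k=S^k$, $k\geq6$, and \eqref{range} holds. We write $\|\cdot\|$ for the $L^2$ norm and $\langle u,v\rangle=\re\int u\bar v$. We set $f(u)=|u|^\al u$, $F(u)=|u|^{2+\al}/(2+\al)$ and
$$
\NN_a(w)=f(a+w)-f(a)-f'(a)w,\qquad \Res U=i\de_tU+\Delta U+f(U),
$$
where $f'$ is the real differential. Since $\al<1$,
\begin{equation}\label{pt}
\begin{gathered}
|f'(a+w)-f'(a)|\leq C\min\{|w|^\al,|a|^{\al-1}|w|\},\\
|\NN_a(w)|\leq C\min\{|w|^{1+\al},|a|^{\al-1}|w|^2\}.
\end{gathered}
\end{equation}
We fix $\ep>0$, small in terms of $n,k,\al$ and with $1/\ep$ an integer, and we put
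$$
p=\ep^{-5},\qquad P=5p,\qquad \delta=\ep^8.
$$
Multiplicative constants may depend on $\ep$. Constants $c,C$ which appear in exponents depend only on $n,k,\al$. All frequencies $N$ are even integers, large in terms of the other parameters.
\end{notation}

\section{Some facts on the euclidean ground state}\label{eucl}

Let $a_0=(1+\al/2)^{-(k-1)/2}$, let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=a_0Q^{1+\al}$ on $\R^n$, and set
$$
L_+=-\Delta+1-(1+\al)a_0Q^\al,\qquad L_-=-\Delta+1-a_0Q^\al .
$$
For $\kappa\geq0$ let $\LL^0_\kappa$ be the generator on $L^2\times L^2$ of the system
\begin{equation}\label{model}
\de_tw_1=(L_-+\kappa^2)w_2,\qquad \de_tw_2=-(L_++\kappa^2)w_1 .
\end{equation}
We use the following classical facts \cite{W,Kw}. One has $L_-\geq0$. The operator $L_+$ has no radial kernel and has exactly one negative eigenvalue $-\kappa_*^2$, with a positive eigenfunction. Since $\al<4/n$, the spectrum of $\LL_0^0$ is imaginary.

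For $\kappa>0$ the essential spectrum of $\LL_\kappa^0$ is imaginary. Its eigenvalues $\zeta$ correspond to the eigenvalues $-\zeta^2$ of the self-adjoint operator $(L_-+\kappa^2)^{1/2}(L_++\kappa^2)(L_-+\kappa^2)^{1/2}$, which has as many negative eigenvalues as $L_++\kappa^2$. Hence the spectrum in $\{\re\zeta>0\}$ is empty for $\kappa\geq\kappa_*$, and consists of one simple real eigenvalue $\sigma(\kappa)$ for $0<\kappa<\kappa_*$. Extended by zero, $\sigma$ is continuous. We put $\sigma_*=\max\sigma$.

The eigenfunction $(\psi_\kappa,\tilde\psi_\kappa)$ is real and radial, and $\sigma\int\psi_\kappa\tilde\psi_\kappa=\langle(L_-+\kappa^2)\tilde\psi_\kappa,\tilde\psi_\kappa\rangle>0$. We normalize it by $\int\psi_\kappa\tilde\psi_\kappa=1$. Its equation has the form
\begin{equation}\label{eig}
(1+\kappa^2\mp i\sigma-\Delta)(\psi_\kappa\pm i\tilde\psi_\kappa)=a_0Q^\al\big((1+\al)\psi_\kappa\pm i\tilde\psi_\kappa\big),
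\end{equation}
so it is an analytic function of $\kappa\in(0,\kappa_*)$ with values in $e^{-|x|}L^\infty$.

\begin{lem}\label{coupling}
There is a compact interval $I_0\subset(0,\kappa_*)$ of positive length on which $\sigma\geq\sigma_*-\ep^5$ and on which neither of the following functions vanishes:
$$
a_1(\kappa)=\int_{\R^n}Q^{\al-1}\psi_\kappa\,dx,\qquad a_2(\kappa)=\int_\R(Q\psi_\kappa)(x_1,0)\,dx_1 .
$$
\end{lem}

\begin{proof}
Both functions are analytic, so it is enough to see that they are not identically zero. We have $(L_++\kappa^2)\psi_\kappa=-\sigma^2(L_-+\kappa^2)^{-1}\psi_\kappa$, and $\sigma\to0$ as $\kappa\to\kappa_*$. Thus $\pm\psi_\kappa/\|\psi_\kappa\|$ tends to the positive eigenfunction of $L_+$. By \eqref{eig} the convergence holds in $e^{-|x|}L^\infty$. Hence $a_1a_2\neq0$ near $\kappa_*$.
\end{proof}

\section{An auxiliary problem: a single ring}\label{rings}

We write the points of $S^k$ as $y=(re^{i\theta},z)$, with $z\in\R^{k-1}$ and $r^2+|z|^2=1$. Let
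$$
D=-i\de_\theta,\qquad B=-\Delta_y-D(D+k-1).
$$
On spherical harmonics of degree $\ell$ one has $|D|\leq\ell$, and therefore $B\geq0$. Given $N$, we set
$$
\om=N^{\ep^3},\qquad v=N^{1+\ep},\qquad H=-\Delta_x+(D-N)^2+B .
$$
The substitution
\begin{equation}\label{frame}
u=e^{i(vx_1-v^2t+N^2t+\om t)}\,\tilde u\big(t,x-2vte_1,\theta-(2N+k-1)t,z\big)
\end{equation}
turns \eqref{NLS} into $i\de_t\tilde u=(H+\om)\tilde u-f(\tilde u)$. A {\em frame of frequency $N$} is this substitution composed with a fixed rotation of $S^k$ and a fixed translation in $x_1$. Its {\em center} is the value of $x_1$ which corresponds to the origin, and it moves with speed $2v$. We denote a function by the same letter in a frame and in the original variables. In this section we work in the frame unless we say otherwise.

For $m\geq0$ we have $B(r^me^{im\theta}h(z))=-r^me^{im\theta}A_mh$, where
$$
A_m=\Delta_z-(z\cdot\nabla_z)^2-(k+2m-1)\,z\cdot\nabla_z
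$$
is the Laplacian of $S^{k+2m}$ acting on functions of $z$. Let $E_m$ be the average over $S^k$ with weight $r^{2m}$. Let $Y$ be the space of continuous functions $h(x,z)$, radial in $x$ and in $z$, with finite norm $\sup e^{(1-\delta)|x|}|h|$.

\begin{lem}\label{resolvent}
Let $|m-N|\leq C\sqrt\om$ and $R_m(\nu)=(\nu-\Delta_x-\om^{-1}A_m)^{-1}$. Then
$$
R_m(\nu)=(\nu-\Delta_x)^{-1}E_m+O(N^{-1/3})
$$
in operator norm. This holds on $L^2(r^{2m}dx\,dy)$ for $\nu$ in a compact subset of $\mathbb C\setminus(-\infty,0]$, and on $Y$ for $\re\nu\geq1-\delta$. In the second case we also have $\|\,|\nabla_{x,y}R_m(\nu)h|\,\|_Y\leq C\|h\|_Y$.
\end{lem}

\begin{proof}
The first case holds because the spectral gap of $A_m$ is $2m+k$. For the second, write $R_m(\nu)=\int_0^\infty e^{-\nu t}e^{t\Delta_x}e^{tA_m/\om}dt$. The Ricci curvature of $S^{k+2m}$ is at least $N$, so the reverse local Poincar\'e inequality \cite[Theorem 4.7.2]{BGL} gives
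\begin{equation}\label{mix}
\|(e^{tA_m}-E_m)h\|_\infty\leq\pi\|\nabla_y e^{tA_m}h\|_\infty\leq Ct^{-1/2}e^{-Nt/2}\|h\|_\infty .
\end{equation}
In the weighted norm, $e^{t\Delta_x}$ and $t^{1/2}\nabla_xe^{t\Delta_x}$ are $O((1+t)^Ce^{(1-\delta)^2t})$. Integration in $t$ gives the gradient bound and an error $O(\om N^{-1/2})$.
\end{proof}

We shall combine this lemma with the elementary formula
\begin{equation}\label{average}
E_{N+l}(r^{N\al+l'})=a_0+O(N^{-1/2}),\qquad |l|,|l'|\leq C\sqrt\om,
\end{equation}
and with the fact that $1-ST$ is invertible whenever $1-TS$ is, with inverse $1+S(1-TS)^{-1}T$. In formulas for functions on $\R^n\times S^k$, the elements of $Y$ are evaluated at $(\sqrt\om x,z)$.

\begin{prop}\label{ring}
There is $G\in Y$ with $\|G-Q\|_Y\leq N^{-c}$, $\|\,|\nabla G|\,\|_Y\leq C$ and $G\geq ce^{-(1+\delta)|x|}$, such that
$$
\Phi=\om^{1/\al}e^{iN\theta}W,\qquad W=r^NG,
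$$
solves $(H+\om)\Phi=f(\Phi)$.
\end{prop}

\begin{proof}
We solve $G=R_N(1)(r^{N\al}G_+^{1+\al})$ among real functions in $Y$. The right hand side is a $C^{1,\al}$ map, and $Q$ is a solution up to $O(N^{-1/3})$. The operator $(1-\Delta)^{-1}L_+$ is the identity minus a compact operator, and it is injective on radial functions. By the preceding remarks, the linearization at $Q$ has a uniformly bounded inverse. The contraction principle gives $G$, and Lemma \ref{resolvent} bounds its gradient. Finally \eqref{mix} and \eqref{average} give $G\geq c\int_1^\infty e^{-t}e^{t\Delta_x}1_{|x|\leq1}\,dt\geq ce^{-(1+\delta)|x|}$.
\end{proof}

It follows that $|\nabla(f'(\Phi))|\leq N^2$ and that, for $|l|\leq C\sqrt\om$,
\begin{equation}\label{weights}
cW^{1+\al/2}\leq r^{N+l}e^{-(1-\delta)\sqrt\om|x|}\leq CW^{1-2\delta}.
\end{equation}

Next we study the real linear operator $\LL=-i(H+\om-f'(\Phi))$. To an integer $l$ we associate $\kappa=|l|/\sqrt\om$. We call $l\geq1$ {\em unstable} if $\sigma(\kappa)\geq2\ep$, and {\em fast} if $\sigma(\kappa)\geq\frac23\sigma_*$. We fix an even $l_0$ for which $\kappa\in I_0$.

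\begin{prop}\label{linear}
For each unstable $l$ there are $\sigma_l=\sigma(\kappa)+O(N^{-c})$ and
$$
(p_l,q_l)=(\psi_\kappa+i\tilde\psi_\kappa,\psi_\kappa-i\tilde\psi_\kappa)+O_Y(N^{-c})
$$
such that
$$
w[c]=\om^{1/\al}\sum_l\Big(c_l\,p_l\,r^{N+l}e^{i(N+l)\theta}+\overline{c_l\,q_l}\,r^{N-l}e^{i(N-l)\theta}\Big)
$$
solves $\de_tw=\LL w$ whenever $\dot c_l=\om\sigma_lc_l$. The spectral projection onto these modes is $\Pi w=w[Z(w)]$, where
\begin{equation}\label{Z}
Z_l(w)=\frac{\int\big(p_l\,r^{N+l}e^{-i(N+l)\theta}w-q_l\,r^{N-l}e^{i(N-l)\theta}\bar w\big)}{\om^{1/\al}\int\big(p_l^2r^{2N+2l}-q_l^2r^{2N-2l}\big)} .
\end{equation}
Moreover, for $t\geq0$,
\begin{equation}\label{dich}
\|\Pi\|\leq C,\qquad \|e^{t\LL}(1-\Pi)\|\leq Ce^{3\ep\om t},\qquad |Z_l(w)|\leq N^k\int W^{1-2\delta}|w| .
\end{equation}
\end{prop}

\begin{proof}
The operator $\LL$ only couples the Fourier coefficients $w_{N+l}$ and $\overline{w_{N-l}}$ in $\theta$. We rescale $t$ by $\om$ and $x$ by $\sqrt\om$, and we study the resolvent of the resulting block $\LL_l$ for $\re\zeta\geq\ep$.

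Up to factors $\pm i$, the diagonal entries of $\zeta-\LL_l$ are $T_\pm\mp i\zeta$, with $T_\pm$ self-adjoint and $T_\pm\geq\kappa^2-C$. The off-diagonal entries are bounded. Both diagonal entries have inverses of norm at most $1/\ep$. If $\kappa^2+|\zeta|$ is large, one of these inverses is $O((\kappa^2+|\zeta|)^{-1})$. Eliminating one unknown, we see that the resolvent is then uniformly bounded.

There remains a bounded set of $(\kappa,\zeta)$. Put $w_{N+l}=r^{N+l}p$ and $\overline{w_{N-l}}=r^{N-l}q$. The resolvent equation becomes
\begin{align*}
p&=R_{N+l}(1+\kappa^2-i\zeta)\Big[r^{N\al}G^\al\big((1+\tfrac\al2)p+\tfrac\al2r^{-2l}q\big)+h_1\Big],\\
q&=R_{N-l}(1+\kappa^2+i\zeta)\Big[r^{N\al}G^\al\big((1+\tfrac\al2)q+\tfrac\al2r^{2l}p\big)+h_2\Big].
\end{align*}
If we replace $R_m(\nu)$ by $(\nu-\Delta_x)^{-1}E_m$ and $G$ by $Q$, and use \eqref{average}, we get the resolvent equation of \eqref{model} in the unknowns $w_1\pm iw_2$. Hence
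\begin{equation}\label{conv}
(\zeta-\LL_l)^{-1}=(\zeta-\LL^0_\kappa)^{-1}\operatorname{diag}(E_{N+l},E_{N-l})+O(N^{-c})\qquad\text{if }|\zeta-\sigma(\kappa)|\geq\delta .
\end{equation}
This holds in $L^2$, and also in $Y$ if $|\im\zeta|\leq\delta$.

For unstable $l$ we integrate \eqref{conv} over the circle $|\zeta-\sigma(\kappa)|=\delta$. We obtain a uniformly bounded projection of rank one, together with $\sigma_l,p_l,q_l$. Formula \eqref{Z} holds because $\LL_l$ is the product of $\operatorname{diag}(-i,i)$ and a real symmetric operator. The integral in its denominator is $(4i+O(N^{-c}))\om^{-n/2}\int_{S^k}r^{2N}$, and \eqref{weights} gives the bound on $Z_l$.

On the kernel of $\Pi$ the resolvent is bounded in $\{\re\zeta\geq3\ep\}$, uniformly in $l$ and $N$; inside the circles we use the maximum principle. Recall the Gearhart--Pr\"uss theorem \cite{Pr}: a $C_0$ semigroup on a Hilbert space whose resolvent is bounded in $\{\re\zeta\geq a\}$ is $O(e^{at})$. Applied to the direct sum over all $l$ and $N$, it completes the proof.
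\end{proof}

We now pass to nonlinear approximate solutions. Fix a smooth $\chi_0$ which is $0$ on $[0,1]$, is $1$ on $[2,\infty)$ and takes values in $(0,1)$ in between. Put $\chi=\chi_0(N^PW)$. Then
\begin{equation}\label{supp}
\supp\chi\subset\{\sqrt\om|x|+N|z|^2\leq C\log N\}.
\end{equation}
We call $\{\chi=1\}$ the {\em core}. From now on $c(t)$ denotes a solution of $\dot c_l=\om\sigma_lc_l$ supported on the fast modes, and $|c|=\sum|c_l|$.

\begin{prop}\label{approx}
On a time interval contained in $[0,1]$ on which $|c(t)|\leq CN^{-\ep}$, there is a smooth function $U=U[c]=\chi^P(\Phi+w[c]+\tilde w)$ such that
\begin{gather}
|\tilde w|\leq C|c|^2\om^{1/\al}W^{1-2\delta},\label{U1}\\
|\de_tU|+|\nabla_xU|+|(D-N)U|\leq C\om^{1+1/\al},\qquad\langle HU,U\rangle\leq\om^CN^{-(k-1)/2},\label{U2}
\end{gather}
and, in the original variables,
\begin{equation}\label{U3}
|U|^\al+|U|^{\al-1}\big(v^{-1}|\nabla U|+v^{-2}|\de_tU|\big)\leq C\om,\qquad\|\Res U\|_{H^1}\leq N^{-P/2}.
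\end{equation}
If the interval starts at $0$, there is also a $C^3$ function $U^0[c]$, with the same support and the same initial value, which satisfies \eqref{U3} and
\begin{equation}\label{U4}
\|U^0[c]-U[c]\|_{H^1}\leq N^{-P/2},\qquad\|\Res U^0[c](t)\|_{H^1}\leq N^{-P/2}t^p .
\end{equation}
\end{prop}

\begin{proof}
\step{First step: construction of $U[c]$.}
Let $w_1=w[c]$. For $2\leq j\leq P/\ep$ we solve $(\de_t-\LL)w_j=ig_j$, where $g_j$ is the part of degree $j$ in $(c,\bar c)$ of the Taylor expansion of $f(\Phi+w_1+\dots+w_{j-1})$ at $\Phi$. We claim that $|w_j|\leq C|c|^j\om^{1/\al}W^{1-2\delta}$.

By induction, $g_j$ is a sum of monomials in $(c,\bar c)$. Each coefficient is a single Fourier mode $N+l$ with $|l|\leq C\sqrt\om$, and is bounded by $C\om^{1+1/\al}W^{1+\al-2\delta j}$. By \eqref{weights} it lies in $r^{N+l}Y$. The time dependence is $e^{\om\zeta t}$ with $\re\zeta\geq\frac54\sigma_*$ and $|\im\zeta|\leq\delta$. So \eqref{conv} in $Y$ defines $w_j$, and \eqref{weights} gives the claim. We set $\tilde w=\sum_{j\geq2}w_j$.

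On $\supp\chi$ we have $|c|W^{-2\delta}\leq N^{-\ep/2}$. Thus the residual of $\Phi+\sum w_j$ is a Taylor remainder, bounded by $C\om|c|^{1+P/\ep}|\Phi|\leq CN^{-P}|\Phi|$. Near $\supp\chi$ the positive function $W$ satisfies $|\Delta W|\leq CN^2W$. By the Harnack inequality and interior estimates on balls of radius $1/N$, each derivative of $\Phi$, of $w_j$ or of the remainder costs at most a factor $CN$ in these bounds. Outside the core $W\leq 2N^{-P}$. This proves \eqref{U3}. The first part of \eqref{U2} follows from the gradient bound in Lemma \ref{resolvent}. The second follows from the equation and \eqref{supp}.

\step{Second step: construction of $U^0[c]$.}
On $\{\chi>0\}$ write locally $U=e^S$, and put $\Upsilon=N/\chi$ and
$$
T=\frac{\Res U}U=i\de_tS+\Delta S+\nabla S\cdot\nabla S+(2N+k-1)DS-N^2-\om+e^{\al\re S}.
$$
Count each time derivative twice in the order $|\beta|$ of $\de^\beta$. By the first step,
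\begin{equation}\label{symbol}
|\de^\beta S|\leq C_\beta\Upsilon^{|\beta|}\quad(|\beta|\geq1),\qquad|\de^\beta T|\leq C_\beta\,\varrho\,\Upsilon^{2+|\beta|},
\end{equation}
where $\varrho=N^{-P}$ in the core and $\varrho=1$ outside. Let $\vartheta\in C_c^\infty(\R)$ equal $1$ near $0$. For $j=0,\dots,p-1$ in turn, add to $S$ the function
$$
S_j=\frac{i\,t^{j+1}}{(j+1)!}\,(\de_t^jT)|_{t=0}\ \vartheta(\Upsilon^2t),
$$
and recompute $T$. Since $|\de^\beta S_j|\leq C_\beta\varrho\Upsilon^{|\beta|}$ for all $\beta$, the bounds \eqref{symbol} are preserved. The step of index $j$ removes the coefficient of $t^j$ in $T$ and leaves the lower ones unchanged. At the end,
$$
|T|+\Upsilon^{-1}|\nabla T|\leq C\varrho\,\Upsilon^{2+2p}t^p .
$$
As $\varrho|U|\leq C\om^{1/\al}N^{-P}\chi^P$ and $P=5p$, the new function has the stated properties.
\end{proof}

\begin{remark}\label{dense}
Let $\phi\in C_c^\infty$, $a>0$ and $\chi=\chi_0(|\phi|/a)$. The functions $\varphi_*=\chi^P\phi$ are dense in $H^1$, since they tend to $\phi$ as $a\to0$. The second step applies to $U=\varphi_*$ in the original variables, with $\Upsilon=1/\chi$ and $\varrho=1$. It gives a function $U_{-1}^0$ on $[0,1]$, with initial value $\varphi_*$ and fixed compact support, such that $\|\Res U_{-1}^0(t)\|_{H^1}\leq Ct^p$ and the first bound in \eqref{U3} holds with $v=\om=1$.
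\end{remark}

\section{Construction of the chain of rings}\label{chain}

We first compute the effect on a ring of frequency $N$ of a passing ring of frequency $N'=N^{1/\ep}$. Objects attached to $N'$ carry a prime. We write $X\lea X_1$ for $X\leq CN'^{C\ep}X_1$, so that $N,\om,\om'\lea1$ and $v'\lea N'$. We set
$$
\mu=N'^{-(k-1)/4},\qquad\eta=\mu^2/N' .
$$
Thus $\mu$ is roughly the $L^2$ norm of the passing ring, and $\eta$ will be the size of the impulse. A quantity is {\em negligible} if it is $O(N'^{-10k})$.

We say that $c$ is {\em active at time $t$} if it is supported on even modes and
$$
|c(t)|=N^{-\ep},\qquad|c_{l_0}(t)|\geq\om^{-3/5}|c(t)| .
$$

\begin{prop}\label{kick}
Let a frame of frequency $N'$ be given and let $c'$ be active at time $t'$. Put $b^+=U'[c']$ and $b^-=U'[0]$. There is a frame of frequency $N$, with the same center at time $t'$, such that the numbers
$$
\beta_l^\pm=\int_{|t-t'|\leq1/\om'}e^{-\om\sigma_l(t-t')}Z_l\big(i\NN_\Phi(b^\pm)\big)\,dt\qquad(l\text{ unstable})
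$$
vanish for odd $l$ and satisfy
$$
|\beta_l^\pm|\lea\eta\lea|\beta_{l_0}^+-\beta_{l_0}^-|,\qquad|\beta_l^+-\beta_l^-|\leq C|\beta_{l_0}^+-\beta_{l_0}^-| .
$$
\end{prop}

\begin{proof}
Put $\kappa'=l'/\sqrt{\om'}$, and let $\theta_0$ maximize the modulus of
$$
\Gamma(\theta')=\sum_{l'}a_1(\kappa')\re\big(c'_{l'}(t')e^{il'\theta'}\big).
$$
Taking the Fourier coefficient of index $l'_0$, we get from Lemma \ref{coupling}
\begin{equation}\label{Gamma}
|\Gamma(\theta_0)|\geq c\,\om'^{-3/5}N'^{-\ep}.
\end{equation}
We choose the new frame so that at time $t'$ the two equators meet orthogonally, with the point $\theta=0$ at $\theta'=\theta_0$.

The functions $\Phi$ and $b^\pm$ are even under $y\mapsto-y$, so $\beta_l^\pm=0$ for odd $l$. The region $|x|\geq1$ of the new frame contributes a negligible amount. In the remaining region, $b^\pm$ is supported where $|t-t'|\leq2/v'$ and where $y$ lies in a tube of measure $\lea\mu^2$. This gives $|\beta_l^\pm|\lea\eta$.

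\step{First step: averaging over the phase.}
By \eqref{frame} and \eqref{U2}, in the original variables $b^\pm=e^{-i\Omega t}\tilde b^\pm$, with $\Omega\geq N'^2$ and $|\de_t\tilde b^\pm|\lea N'$. The time derivatives of $\Phi$, of $f'(\Phi)$ and of the kernel of $Z_l$ are $\lea1$. Cutting time into periods, we may replace $\NN_\Phi(b^\pm)$ by its average over the phase of $b^\pm$, with an error $\lea\eta/N'$ in $\beta_l^\pm$. This average is $\Phi\,g(|\Phi|,|b^\pm|)$, where
$$
g(s,\rho)=\frac1{2\pi}\int_0^{2\pi}|s+\rho e^{i\tau}|^\al\Big(1+\frac\rho s\cos\tau\Big)d\tau-s^\al .
$$
Expanding in $s/\rho$ when $\rho\geq2s$, and using \eqref{pt} otherwise, we find
$$
\rho\,\de_\rho g=\al(1+\tfrac\al2)\rho^\al+O(s^{3\al/4}\rho^{\al/4}).
$$
On the support, $|b^+|/|b^-|=1+\re(w'[c']/\Phi')+O(|c'|^2W'^{-4\delta})$. Also $|\Phi|^\al\leq C\om=C\om'^\ep$. Propositions \ref{ring} and \ref{linear} then show that $\mathcal V=g(|\Phi|,|b^+|)-g(|\Phi|,|b^-|)$ is given in the primed frame by
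\begin{equation}\label{V}
\frac{\mathcal V}{\al(2+\al)\om'}=r'^{N'\al}\sum_{l'}Q^{\al-1}\psi_{\kappa'}\re\big(c'_{l'}e^{il'\theta'}\big)+O\big(\om'^{-2/3}N'^{-\ep}W'^{\al/8}\big).
\end{equation}

\step{Second step: integration.}
Since $\mathcal V$ is real, \eqref{Z} gives, with $C_N>0$ independent of $l$,
\begin{equation}\label{ZV}
Z_l(i\Phi\mathcal V)=C_N\int\mathcal V\,e^{-il\theta}\Big(r^{2N}Q\psi_\kappa+O\big(N^{-c}r^Ne^{-\sqrt\om|x|}\big)\Big).
\end{equation}
We insert \eqref{V} and make three approximations.
\begin{itemize}
\item For $|t-t'|\leq2/v'$ we freeze $c'$, the exponential in $\beta^\pm_l$ and the rotations of both frames. The relative error is $O(\sqrt{\om'}N'/v')$.
\item On the primed equator $r=|\cos(\theta'-\theta_0)|$. So the weight $r^N$ confines $\theta'$ to distance $N^{-1/3}$ from $\theta_0$ or $\theta_0+\pi$. For even $l,l'$ we replace $e^{-il\theta}$ by $1$, $e^{il'\theta'}$ by $e^{il'\theta_0}$, and $r$ by its value on that equator. The relative error is $O(\sqrt{\om'}N^{-1/3})$.
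\item In \eqref{ZV} we replace $(Q\psi_\kappa)(\sqrt\om x)$ by $(Q\psi_\kappa)(\sqrt\om x_1,0)$. This function is smooth and radial, so the relative error is $O(\om/\om')$.
\end{itemize}
Since $\om'=N^{\ep^2}=N'^{\ep^3}$, all these errors are $O(\om'^{-2/3})$. The integral over $(t,x,y)$ now factorizes, and for even $l$ we obtain
$$
\beta_l^+-\beta_l^-=\Lambda\Big(a_2(\kappa)\Gamma(\theta_0)+O\big(\om'^{-2/3}N'^{-\ep}\big)\Big).
$$
Here $\Lambda$ is independent of $l$. It is comparable to $\mu^2/v'$ times fixed powers of $N,\om,\om'$, so $\eta\lea\Lambda$. We conclude by \eqref{Gamma} and Lemma \ref{coupling}.
\end{proof}

Now fix $\varphi_*$ as in Remark \ref{dense}, choose $N_0$ large, and set $N_{j+1}=N_j^{1/\ep}$. Given $J\geq 1$, we define frames, times $t_j$ and coefficients $c_j$ for $j=J,J-1,\dots,0$. They depend on $J$, but none of the estimates does.

Let $t_J=2/\om_J$, and let $c_J$ be supported on the mode $l_0$ and active at $t_J$. Suppose that $c_{j+1}$ is active at $t_{j+1}$. Proposition \ref{kick} provides the frame of frequency $N_j$. On the fast modes we prescribe
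\begin{equation}\label{choice}
c_j^0(t_{j+1})=-\beta^-,\qquad c_j(t_{j+1})=\beta^+-\beta^-,
\end{equation}
and we set
$$
U_j^0=U^0[c_j^0],\qquad U_j^+=U[c_j],\qquad U_j^-=U[0].
$$
The function $U_j^0$ describes the $j$-th ring before it is hit, and $U_j^\pm$ describe it afterwards. For $j=J$ we only define $U_J^\pm$.

Let $t_j$ be the first time after $t_{j+1}$ at which $|c_j|=N_j^{-\ep}$. By Proposition \ref{kick},
\begin{equation}\label{times}
c\log N_{j+1}\leq\om_j(t_j-t_{j+1})\leq \frac{k}{\sigma_*}\log N_{j+1}.
\end{equation}
During this time any other mode gains on the mode $l_0$ a factor at most $N_{j+1}^{C\ep^5}=\om_j^{C\ep}$. There are $O(\sqrt{\om_j})$ modes. Hence $c_j$ is active at $t_j$ and the recursion continues. Note that $t_j\leq\om_j^{-1/2}$.

Finally we translate all the frames so that the center of the frame of index $0$ is $0$ at time $t_0$. We put
$$
s_j=t_j-1/\om_j,\qquad V_j^0=\sum_{i=-1}^jU_i^0,\qquad V_j^\pm=U_j^\pm+V_{j-1}^0 .
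$$
For $t\leq s_j$ the $j$-th center lies to the left of the preceding one, at distance at least $v_j/\om_j$. So for $t\leq s_j$ the terms of each of these sums have disjoint supports, contained in $\{|x_1|\leq Cv_j\}$.

\section{Control of the exact solutions}\label{control}

In this section $u$ is one of the following:
\begin{itemize}
\item any weak solution of \eqref{NLS}, if $\al\leq2/(n+k-2)$;
\item the $H^1$ solution of the equation in which $f$ is truncated at a height much larger than all the rings of index at most $J$ (see the appendix).
\end{itemize}
In the second case $f,F,\E$ denote the truncated quantities, and \eqref{pt} still holds. In both cases $f(u)\in L^\infty_tL^2$. We assume that $u$ has a fixed bound in $L^\infty_tH^1$, and we put $d(t)=\E(u(0))-\E(u(t))\geq0$.

The next lemma is proved in the appendix.

\begin{lem}\label{rel}
Let $V$ be a $C^3$ function with compact support in space and a fixed bound in $L^\infty_tH^1$. Put $w=u-V$, $e=\Res V$ and
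$$
\mathcal P=\int\big(F(V+w)-F(V)-\re(f(V)\bar w)\big).
$$
For every bounded real Lipschitz function $\chi(x)$,
\begin{equation}\label{mass}
\frac d{dt}\|\chi w\|\leq C\big\||V|^\al\chi w\big\|+2\|\nabla\chi\cdot\nabla w\|+\|\chi e\| .
\end{equation}
Moreover
\begin{gather}
\Big|\frac d{dt}\Big(\frac12\|\nabla w\|^2-\mathcal P+d\Big)\Big|\leq\int|\de_tV||\NN_V(w)|+C\|e\|_{H^1}\|w\|_{H^1},\label{energy}\\
\Big|\frac d{dt}\langle Dw,w\rangle\Big|\leq2\int|\nabla V||\NN_V(w)|+2\|e\|\|w\|_{H^1},\label{ang}\\
|\mathcal P|\leq C\int\big(|V|^\al|w|^2+|w|^{2+\al}\big)\leq\frac14\|\nabla w\|^2+C(1+\|V\|_\infty^\al)\|w\|^2 .\label{pot}
\end{gather}
\end{lem}

The ring of frequency $N'$ has energy about $N'^2\mu^2$, which is too large for our purpose. We therefore use a quadratic form adapted to its motion. For a function $\xi(x_1)$ with $0\leq\xi\leq v'$, put $\nu=N'\xi/v'$ and
$$
\J(w)=\|\nabla_xw-i\xi we_1\|^2+\|(D-\nu)w\|^2+\langle Bw,w\rangle .
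$$
Here $D$ and $B$ refer to the equator of that ring. With $m_1=\im(\bar w\de_1w)$ and $m_\theta=\im(\bar w\de_\theta w)$, we have
\begin{equation}\label{expand}
\begin{gathered}
\J(w)=\|\nabla w\|^2-(k-1)\langle Dw,w\rangle+\mathcal I(w),\\
\mathcal I(w)=\int\big((\xi^2+\nu^2)|w|^2-2\xi m_1-2\nu m_\theta\big).
\end{gathered}
\end{equation}

\begin{lem}\label{moving}
{\rm (i)} For every $a>0$ and $w\in H^1$,
$$
\int|w|^{2+\al}\leq a\J(w)+C_a\|w\|^2\big(1+\|w\|/\mu\big)^C .
$$
{\rm (ii)} Let $\xi$ be a smooth solution of $\de_t\xi+2\xi\de_1\xi=0$ such that $\de_1\xi$ has compact support. If $w=u$ near $\supp\xi$, then
$$
\frac d{dt}\mathcal I(w)\leq C\|\de_1\xi\|_\infty\Big(\J(w)+\int|w|^{2+\al}\Big)+\|\de_1^3\xi\|_\infty\|w\|^2 .
$$
\end{lem}

\begin{proof}
(i) Let $X=\J(w)+\|w\|^2$. Take a smooth partition $\phi_1(r)^2+\phi_2(r)^2=1$ with $r\geq\frac14$ on $\supp\phi_1$ and $r\leq\frac12$ on $\supp\phi_2$. By \eqref{expand}, $\J(\phi_1w)+\J(\phi_2w)\leq CX$. Put $h_i=|\phi_iw|$. The diamagnetic inequality gives $\|\nabla_xh_i\|^2+\|\de_\theta h_i\|^2\leq CX$.

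Consider the form
$$
\int\big(|\nabla_yw|^2-2\nu m_\theta+\nu^2|w|^2\big)=\|(D-\nu)w\|^2+\langle Bw,w\rangle+(k-1)\langle Dw,w\rangle .
$$
The vector field $\de_\theta$ has length $r\leq1$, so the integrand is at least $|\nabla_y|w||^2$. Applied to $\phi_1w$, this gives $\|\nabla_yh_1\|^2\leq CN'X$. Where $r\leq\frac12$ the integrand is at least $\frac12|\nabla_yw|^2$. Applied to $\phi_2w$, this gives $\|\nabla_yh_2\|^2\leq CX$.

We use the Gagliardo--Nirenberg inequality for $h_2$, and for $h_1$ in the coordinates $(x,\theta,\sqrt{N'}z)$. With $\tau=(n+k)\al/2<2$ we obtain
$$
\int|w|^{2+\al}\leq C\mu^{-\al}\|w\|^{2+\al-\tau}X^{\tau/2}.
$$
The Young inequality gives (i).

(ii) Near $\supp\xi$, after integration in all the variables except $x_1$, we have
\begin{gather*}
\de_t|w|^2=-2\de_1m_1,\qquad\de_tm_\theta=-2\de_1\re(\de_1w\,\de_\theta\bar w),\\
\de_tm_1=-\de_1\Big(2|\de_1w|^2-\frac12\de_1^2|w|^2-\re(f(w)\bar w)+2F(w)\Big).
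\end{gather*}
These laws are justified by regularization with $(1-a\Delta)^{-1}$, $a\to0$, because $u\in L^\infty_tH^1$ and $f(u)\in L^\infty_tL^2$. Using the equation for $\xi$, we find
\begin{align*}
\frac d{dt}\mathcal I(w)={}&-4\int\de_1\xi\,|\de_1w-i\xi w|^2-4\int\de_1\nu\,\re\Big[(\de_1w-i\xi w)\overline{(\de_\theta w-i\nu w)}\Big]\\
&+\int\de_1^3\xi\,|w|^2+2\int\de_1\xi\,\big(\re(f(w)\bar w)-2F(w)\big).
\end{align*}
Since $N'\leq v'$, this implies (ii).
\end{proof}

We come to the central estimate of the paper.

\begin{prop}\label{induction}
Fix a sign $\pm$, and consider the property
\begin{equation}\label{close}
\|u(s_j)-V_j^\pm(s_j)\|_{H^1}+d(s_j)^{1/2}\leq N_j^{-k}.
\end{equation}
If $0\leq j<J$ and \eqref{close} holds for $j+1$, then it holds for $j$.
\end{prop}

\begin{proof}
We use the notation of Section \ref{chain} with $N=N_j$, $N'=N_{j+1}$ and $t'=t_{j+1}$. We put $b=U_{j+1}^\pm$ and $t_*=t'+1/\om'$. All times are at most $\om^{-1/2}$, and $\om^{-p/2}=N'^{-1/(2\ep)}$. Hence the residuals of $b$, $V_j^0$ and $V_j^\pm$ are negligible in $H^1$, and we omit them. By \eqref{U3}, both $V=V_j^0$ and $V=V_j^\pm$ satisfy
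\begin{equation}\label{tame}
|V|+|V|^{\al-1}(|\nabla V|+|\de_tV|)\lea1 .
\end{equation}
By \eqref{dich}, the region outside the core of $\Phi$ contributes a negligible amount to $Z_l$ and $\Pi$.

\step{First step: the collision.}
On $[s_{j+1},t_*]$ write $u=V_j^0+b+h$. We claim that
\begin{equation}\label{h}
\|h\|\lea\mu/N',\qquad\|h\|_{H^1}+d^{1/2}\lea\mu .
\end{equation}
The supports of $b$ and $V_j^0$ meet only during an interval $I$ of length $\lea1/N'$. The interaction term $e=f(V_j^0+b)-f(V_j^0)-f(b)$ is supported in $\supp b$, whose measure is $\lea\mu^2$. So $\|e\|\lea\mu1_I$ and $\|e\|_{H^1}\lea N'\mu1_I$. Since $|V_j^0+b|^\al\leq C\om'$, \eqref{mass} with $\chi=1$ gives the first bound.

Next we use \eqref{energy} with $V=V_j^0+b$. On $\supp b$ for $t\in I$ we use $|\NN_V(h)|\leq C|h|^{1+\al}$. Everywhere else we use the quadratic bound in \eqref{pt}. The right hand side of \eqref{energy} is then
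$$
\lea N'^2\|h\|^2+1_I\big(N'^2\mu^{1-\al}\|h\|^{1+\al}+N'\mu\|h\|_{H^1}\big).
$$
Its time integral is $\lea\mu^2+\mu\sup_t\|h\|_{H^1}$, and \eqref{pot} gives \eqref{h}.

Now $w=b+h$ solves $\de_tw=\LL w+ig$ in the frame of $\Phi$, where $g=f(V_j^0+w)-f(V_j^0)-f'(\Phi)w$. By \eqref{pt},
$$
|g-\NN_\Phi(b)|\leq C|\Phi|^{\al-1}\big(|b|+|h|+|V_j^0-\Phi|\big)\big(|h|+|V_j^0-\Phi|\big).
$$
The factor $|\Phi|^{\al-1}$ is absorbed by the weight $W^{1-2\delta}$ in \eqref{dich}. In the core the $L^2$ norm of $V_j^0-\Phi$ is $\lea\eta$, and $b$ vanishes there unless $t\in I$. Therefore
$$
\big|Z_l(w(t_*))-e^{\om\sigma_l/\om'}\beta_l^\pm\big|\lea\mu^2/N'^2=\eta/N' .
$$
From now on $V=V_j^\pm$ and $w=u-V$. By \eqref{choice}, \eqref{U1} and \eqref{U4},
\begin{equation}\label{start}
|Z_l(w(t_*))|\lea\eta/N'\ \text{ for fast }l,\qquad|Z_l(w(t_*))|\lea\eta\ \text{ for the other unstable }l.
\end{equation}
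Moreover $w(t_*)-b(t_*)$ satisfies the bounds \eqref{h}.

\step{Second step: a local energy bound on $[t_*,s_j]$.}
Let $L=v'/(3\om')$, so that $L\geq N'$. At time $t_*$ the ring $b$ is located at $x_1=6L+O(v)$, while $\supp V\subset\{x_1<L\}$ at all times. For $i=1,2$ take cutoffs $\chi_i(x_1)$ at scale $L$, equal to $1$ for $x_1\leq iL$ and to $0$ for $x_1\geq(i+1)L$. Put
$$
A(t)=\sup_{[t_*,t]}\|\chi_1w\|,\qquad q(t)=\sup_{[t_*,t]}\|\nabla w\|_{L^2(x_1\leq3L)} .
$$
We claim that
\begin{equation}\label{local}
q\lea\mu+A,\qquad\|\chi_2w\|\lea\mu/N'+A .
\end{equation}
The second bound follows from the first and \eqref{mass}. Lemma \ref{rel} and \eqref{tame} give
\begin{equation}\label{crude}
\|w\|\lea\mu+A,\qquad\|w\|_{H^1}+d^{1/2}\lea N'\mu+A .
\end{equation}
This proves the claim when $A(t)\geq N'\mu$.

Assume $A(t)\leq N'\mu$. Then $q\lea N'\mu$, and \eqref{mass} gives $\|(1-\chi_2)w\|\lea\mu$ up to time $t$. Let $\xi$ solve $\de_t\xi+2\xi\de_1\xi=0$, where $\xi(t_*)$ is a smooth nondecreasing step at scale $L$, equal to $0$ for $x_1\leq4L$ and to $v'$ for $x_1\geq5L$. The method of characteristics shows that $\xi$ remains smooth, vanishes for $x_1\leq4L$, and satisfies
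$$
\int_{t_*}^{s_j}\|\de_1\xi\|_\infty\,dt\leq\frac12\log(1+C\om'),\qquad|\de_1^3\xi|\leq1 .
$$
Consider $\mathcal H=\frac12\J(w)-\mathcal P+d$. At time $t_*$, $\J(b)$ equals $\langle H'b,b\rangle$ computed in the primed frame. So $\mathcal H(t_*)\lea\mu^2$ by \eqref{U2} and \eqref{h}.

Apply Lemma \ref{moving} (i) to $(1-\chi_2)w$, and the usual Gagliardo--Nirenberg inequality to $\chi_2w$, on whose support $\xi=0$. With \eqref{pot} and \eqref{crude} we get
$$
\J(w)+\int|w|^{2+\al}\leq C\mathcal H+CN'^{C\ep}(\mu+A)^2 .
$$
By \eqref{expand}, \eqref{energy}, \eqref{ang}, \eqref{tame} and Lemma \ref{moving} (ii),
$$
\frac d{dt}\mathcal H\leq C\|\de_1\xi\|_\infty\mathcal H+CN'^{C\ep}(\mu+A)^2,
$$
where the first constant depends only on $n,k,\al$. The Gronwall factor is $(1+C\om')^C\lea1$. Hence $\J(w)\lea(\mu+A)^2$, and \eqref{local} follows.

\step{Third step: the bootstrap, and the unstable part.}
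From now on we count time from $t_*$. Put $\lambda=\om\max_l\re\sigma_l$, $\gamma=1/(4k)$ and
$$
\Theta(t)=\Theta_0e^{4\ep\om t}+N'^{-\gamma}\eta e^{\lambda t},\qquad\Theta_0=\mu N'^{-\frac12-\gamma}.
$$
Note that $\Theta_0^2=N'^{-2\gamma}\eta$. Up to the end of our interval, \eqref{times}, Proposition \ref{kick} and the choice of $l_0$ give
\begin{equation}\label{sizes}
e^{\ep\om t}\lea1,\qquad|c_j(t)|\lea\eta e^{\lambda t}\lea1,\qquad\Theta\lea N'^{-\gamma}.
\end{equation}
Initially $A\lea\mu/N'$, which is much smaller than $\Theta$. We assume that $A\leq\Theta$ up to time $t$, and we prove that $\|\chi_1w(t)\|\leq\Theta(t)/2$.

In the frame of $\Phi$,
\begin{equation}\label{eqw}
\de_tw=\LL w+i\big(f'(V)-f'(\Phi)\big)w+i\NN_V(w).
\end{equation}
In the core, $|f'(V)-f'(\Phi)|\leq C\om|c_j|$ and $|\NN_V(w)|\leq C|\Phi|^{\al-1}|w|^2$. By \eqref{dich} and \eqref{start},
$$
\|\Pi w(t)\|\leq N'^{C\ep}\Big(\frac\eta{N'}e^{\lambda t}+\eta e^{\frac34\lambda t}+\int_0^te^{\lambda(t-s)}\Theta^2ds\Big)+C\om\int_0^te^{\lambda(t-s)}|c_j|\Theta\,ds .
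$$
Each of these four terms is $o(\Theta(t))$ as $N\to\infty$. This is clear for the first. For the second, use $\Theta\geq\Theta_0^{1/4}(N'^{-\gamma}\eta e^{\lambda t})^{3/4}$. For the third, \eqref{sizes} gives $\Theta(s)^2\lea N'^{-2\gamma}\eta e^{\lambda s}$. For the fourth, use
$$
|c_j(s)|\Theta(s)\leq\big(N'^{C\ep}\Theta_0+N^{-\ep}N'^{-\gamma}\big)\eta e^{\lambda s}
$$
together with $\om t\leq C\log N'$. Finally $\Pi((1-\chi_1)w)$ is negligible. Thus $\|\Pi(\chi_1w)(t)\|=o(\Theta(t))$.

\step{Fourth step: the remaining part.}
Write $\Theta=\Theta(t)$, and let $\mathsf P$ be the spectral projector of $\sqrt{-\Delta_y}$ on $[0,K]$, where
$$
K=N'^{\gamma/k}\,\frac{\mu+\Theta}\Theta .
$$
Since $\mu^{k/2}\Theta_0^{1-k/2}\leq N'^{-1/8}$, we have
\begin{equation}\label{K}
K^{k/2}\Theta\leq CN'^{\gamma/2}\big(\Theta+\mu^{k/2}\Theta_0^{1-k/2}\big)\lea N'^{-\gamma/2}.
\end{equation}
By \eqref{local}, $\|(1-\mathsf P)\chi_1w\|\lea(\mu+\Theta)/K=N'^{-\gamma/k}\Theta$ up to time $t$. By \eqref{eqw}, $(\de_t-\LL)\mathsf P\chi_1w$ is a sum of four terms. We estimate their contributions to $(1-\Pi)\mathsf P\chi_1w(t)$ by the Duhamel formula and \eqref{dich}.

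The commutator of $\Delta$ with $\chi_1$ contributes $\lea(\mu+\Theta)/N'$, and so does the initial value.

The commutator $[\mathsf P,f'(\Phi)]=\mathsf Pf'(\Phi)(1-\mathsf P)-(1-\mathsf P)f'(\Phi)\mathsf P$ has norm $\lea1/K$ from $H^1$ to $L^2$. It contributes $\lea N'^{-\gamma/k}\Theta$.

We have $\|f'(V)-f'(\Phi)\|_\infty\leq C\|V-\Phi\|_\infty^\al\leq\om^{1/2}$, since $|V_{j-1}^0|^\al\leq C\om^\ep$. The corresponding term contributes at most
$$
C\om^{1/2}\int_0^te^{3\ep\om(t-s)}\Theta(s)\,ds\leq C\om^{-1/2}\Theta .
$$

The last term is $g=i\mathsf P\chi_1\NN_V(w)$. Put $\rho=2/(1+\al)$. The Bernstein inequality on $S^k$, \eqref{pt}, \eqref{local} and \eqref{K} give
$$
\|g\|_{L^\rho_xL^2_y}\leq CK^{k\al/2}\|\chi_2w\|^{1+\al}\lea N'^{-\al\gamma/2}\Theta .
$$
Since $n\al<2$, the Strichartz estimates in the $x$ variable (\cite{TV}, see also \cite[Section 5]{TTV}) imply that $g_1=\int_0^te^{-i(t-s)(H+\om)}g(s)\,ds$ satisfies $\|g_1\|_{L^\infty_tL^2}\leq C\|g\|_{L^\infty_tL^\rho_xL^2_y}$ on intervals of length at most one. As $(\de_t-\LL)g_1=g-if'(\Phi)g_1$, the contribution of $g$ is $\lea N'^{-\al\gamma/2}\Theta$.

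For $\ep$ small, all these contributions are $o(\Theta)$. With the third step this closes the bootstrap. Hence $A\leq\Theta\lea N'^{-\gamma}$ up to $s_j$. Since $k\geq6$, we have $N'\mu\leq N'^{-1/4}$, and \eqref{crude} gives $\|w\|_{H^1}+d^{1/2}\lea N'^{-\gamma}$. This is less than $N^{-k}=N'^{-k\ep}$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{noflow}}

Let $\varphi_J^\pm=V_J^\pm(0)\in C_c^\infty$. By \eqref{supp} and \eqref{U3}, the $j$-th ring has $H^1$ norm at most
$$
N_j^{1-\frac{k-1}4+C\ep}\leq N_j^{-1/8}.
$$
For fixed $j$ and $J\to\infty$, the functions $U_j^0(0)$ are bounded in $C^2$ and supported in a fixed compact set. Along a subsequence, therefore, $\varphi_J^+$ and $\varphi_J^-$ converge in $H^1$ to the same function $\varphi$, and $\|\varphi-\varphi_*\|_{H^1}\leq2N_0^{-1/8}$. Let $\mathcal D$ be the set of all such limits. It is dense by Remark \ref{dense}. In the same way the $H^s$ norm of the $j$-th ring is at most $N_j^{s-(k-1)/4+C\ep}$, which gives the regularity stated in the introduction.

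Let $u_J^\pm$ be solutions with data $\varphi_J^\pm$, of either of the types allowed in Section \ref{control}. They are uniformly bounded in $H^1$. On $[0,s_J]=[0,1/\om_J]$ the residual of $V_J^\pm$ is $O(N_J^{-10k})$ in $H^1$. So Lemma \ref{rel} and \eqref{U3} give \eqref{close} for $j=J$. By Proposition \ref{induction}, \eqref{close} holds for all $0\leq j\leq J$.

Since $c_j$ is active at $t_j$, the orthogonality of the modes and \eqref{U1} give
$$
\|U_j^+(s_j)-U_j^-(s_j)\|\geq c\,\om_j^{-3/5}N_j^{-\ep}N_j^{-(k-1)/4}.
$$
Consequently
\begin{equation}\label{gap}
\sup_{0\leq t\leq\om_j^{-1/2}}\|u_J^+(t)-u_J^-(t)\|\geq N_j^{-k}\qquad\text{for all }J\geq j\geq0 .
\end{equation}
As $\om_j\to\infty$, this proves Theorem \ref{noflow}.

To prove Theorem \ref{main}, take for $u_J^\pm$ the solutions of the truncated equations. By the appendix, along a subsequence they converge in $C([-T,T];L^2)$, for every $T$, to weak solutions $u^\pm$ with initial value $\varphi$. The inequality \eqref{gap} passes to the limit for each $j$.
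\hfill$\Box$

\section{Appendix}

We collect here two standard arguments.

\medskip\noindent{\bf Truncated equations.}
Let $h$ be smooth and nondecreasing on $(0,\infty)$, with $h(s)=s^\al$ for $s\leq1$, $h(s)\leq s^\al$ everywhere, and $h$ constant for $s\geq2$. The truncation at height $R$ is $f_R(u)=R^\al h(|u|/R)u$. It satisfies \eqref{pt} uniformly in $R$. It is globally Lipschitz, so the truncated equation has global $H^1$ solutions which conserve mass and energy \cite[Chapter 3]{C}.

Let $u_J$ be such solutions, with $R_J\to\infty$ and with data converging to $\varphi$ in $H^1$. They are bounded in $L^\infty_tH^1$, and $\de_tu_J$ is bounded in $L^\infty_tH^{-1}$. By \eqref{mass} with $V=0$,
$$
\|\chi u_J(t)\|\leq\|\chi u_J(0)\|+C|t|\,\|\nabla\chi\|_\infty,
$$
so no mass escapes to infinity. Hence a subsequence converges in $C([-T,T];L^2\cap L^{2+\al})$ for every $T$. The limit solves \eqref{NLS}, and the energy inequality follows from weak lower semicontinuity.

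\medskip\noindent{\bf Proof of Lemma \ref{rel}.}
We have $i\de_tw+\Delta w+f(V+w)-f(V)+e=0$, with $w\in L^\infty_tH^1$ and $\de_tw\in L^\infty_tH^{-1}$. By \eqref{pt}, $|f(V+w)-f(V)-f(w)|\leq C|V|^\al|w|$, and $f(w)\bar w$ is real. Pairing the equation with $i\chi^2w$ gives \eqref{mass}.

Next,
$$
\frac12\|\nabla w\|^2-\mathcal P+d=\E(u(0))-\E(V)-\langle\E'(V),w\rangle .
$$
We differentiate the right hand side, using $\E'(V)=i\de_tV-e$ and $\E'(u)-\E'(V)=\E''(V)w-\NN_V(w)$. The result is
$$
-\langle\de_tV,\NN_V(w)\rangle+\langle ie,\E'(u)-\E'(V)\rangle .
$$
Since $\E':H^1\to H^{-1}$ is Lipschitz on bounded sets, \eqref{energy} follows.

The $\theta$ derivative of the integrand of $\mathcal P$ has integral zero. Since $f(u)\in L^\infty_tL^2$, this yields
$$
\frac d{dt}\langle Dw,w\rangle=2\langle\de_\theta V,\NN_V(w)\rangle-2\langle\de_\theta w,e\rangle,
$$
which gives \eqref{ang}. Finally, \eqref{pot} follows from the Taylor formula and the Gagliardo--Nirenberg and Young inequalities.
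\hfill$\Box$

\end{document}
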